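\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\title[The Liouville function on quartic forms]{Sign changes of the Liouville function on binary quartic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if $F$ is a binary quartic form which is not a constant multiple of a square, then $\lambda(F(x,y))$ takes each sign for infinitely many coprime pairs $(x,y)$. We also prove a local--global principle for products of the numbers $x-\theta y$, where $\theta$ is a root of $F$.
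\end{abstract}

\maketitle

\section{Introduction}

Does a binary form such as $x^4+2y^4$ represent infinitely many primes? Heath-Brown \cite{HB} showed that $x^3+2y^3$ does, but we know of no form of degree four for which the question has been answered. A first obstacle is parity: one has to rule out that the number of prime factors of the values is always even. In this paper we rule this out for all quartic forms that are not constant multiples of squares.

Let $\lambda$ be the Liouville function, regarded as the homomorphism $\Q^*\to\{\pm1\}$ that sends $-1$ to $1$ and every prime to $-1$. We put $\lambda(0)=0$. The following homogeneous version of a conjecture of Chowla \cite{Ch} plays a central part in Helfgott's work \cite{H1} on root numbers in families of elliptic curves.

\begin{conj}\label{chowla}
Let $F\in\Z[X,Y]$ be a form that is not a constant multiple of a square. Then
$$\sum_{|x|,|y|\le N}\lambda(F(x,y))=o(N^2).$$
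\end{conj}

It implies the next statement, which is the analogue for forms of a conjecture of Cassaigne et al.\ \cite{C} on polynomials in one variable.

\begin{conj}\label{signs}
For $F$ as above, each of the values $1$ and $-1$ is taken by $\lambda(F(x,y))$ at infinitely many coprime pairs $(x,y)$.
\end{conj}

Conjecture \ref{chowla} is classical in degrees one and two, and Helfgott \cite{H2,H3} proved it in degree three. For products of linear forms it follows from the work of Green, Tao and Ziegler \cite{GT1,GT2,GTZ}. Frantzikinakis and Host \cite{FH} allowed a quadratic factor of a certain kind alongside the linear ones; see \cite{Fr} for the difficulty presented by two irreducible quadratic factors. Diao \cite{D} obtained cancellation for almost all forms of a given degree, with $N$ a small power of the height. For the problem in one variable we refer to Ter\"av\"ainen \cite{T}. None of these results covers all irreducible quartic forms, and to our knowledge Conjecture \ref{signs} has been open in degree four.

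Our main theorem proves it in that degree, and shows that neither sign can be avoided by imposing local conditions. Note that for a form of even degree, $\lambda(F(x,y))$ depends only on the point $(x:y)\in\PP^1(\Q)$.

\begin{thm}\label{main}
Let $F\in\Z[X,Y]$ be a quartic form that is not a constant multiple of a square, and let $\sigma=\pm1$. Then $\lambda(F(x,y))=\sigma$ for infinitely many coprime pairs $(x,y)$. Moreover, the corresponding points $(x:y)$ are dense in $\prod_{v\in S}\PP^1(\Q_v)$ for every finite set $S$ of places of $\Q$.
\end{thm}

The function $\lambda$ enters only at the last step of the proof. What we really determine is a multiplicative group. Suppose that $F$ has non-zero discriminant and that $F(1,0)\ne0$. Let $K=\Q[x]/(F(x,1))$ and let $\theta$ be the class of $x$, so that $F(x,y)=F(1,0)N_{K/\Q}(x-\theta y)$.

\begin{thm}\label{hasse}
An element $\gamma\in K^*$ lies in the group generated by the invertible elements $x-\theta y$ with $x,y\in\Z$ if and only if, for every place $v$, it lies in the subgroup of $(K\otimes\Q_v)^*$ generated by the invertible elements $x-\theta y$ with $x,y\in\Q_v$.
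\end{thm}

Groups generated by the values of a polynomial have been studied by Elliott, who showed for instance that the values of $x(x^2+c)$, $c\neq0$, generate the positive rationals \cite{E}. In this direction we obtain the following.

\begin{thm}\label{values}
Let $F$ be an irreducible quartic form. The non-zero values $|F(x,y)|$ with $x,y\in\Z$ generate a subgroup of finite index in the group generated by the fourth powers and the primes that divide $F(x,y)$ for some coprime $x,y$.
\end{thm}

We use pencils of binary quadratic forms. If $\lambda(F(x,y))$ is constant, then $\lambda\circ N_{K/\Q}$ is trivial on a group $\Gamma$ generated by quotients of elements $x-\theta y$, so we want an element of prime norm in $\Gamma$. After multiplication by a suitable $x-\theta y$, any element of $K$ becomes a quadratic polynomial $A(\theta)$, and if $A$ factors over $\Q$ there is nothing more to do. Otherwise we choose a second quadratic form $B$ and write $F=AB^*-BA^*$. This identity supplies a family of linear transformations of the pencil spanned by $A$ and $B$ that preserve classes modulo $\Gamma$. Those that fix a given member of the pencil do not commute, and so they generate many unipotent transformations. We then construct a prime $\ell$ for which one of these unipotent transformations completes the passage from $A$ to a form that factors. This use of an auxiliary prime is modelled on the use of Dirichlet's theorem in the congruence subgroup problem \cite{BMS,V}, although we need no result from that theory.

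The method requires $F$ to be a $2\times2$ determinant of quadratic forms, and so it stops at degree four. It produces rational points $(x:y)$ with no control on $y$, so it does not apply to polynomials in one variable. It also gives no cancellation in Conjecture \ref{chowla}.

\section{Pencils of quadratic forms}

In this section $k$ is a field of characteristic other than $2$, and $F$ is a binary quartic form over $k$ with four distinct zeros. Zeros are taken in $\PP^1(\bar k)$ unless we say otherwise.

A {\it pencil} is a two-dimensional space $W$ of binary quadratic forms over $k$ with no common zero. Let $A,B$ be a basis. The map $(C,D)\mapsto AD-BC$ from pairs of quadratic forms to quartic forms has kernel spanned by $(A,B)$, and so is onto by a count of dimensions. Hence $F=AB^*-BA^*$ for some quadratic forms $A^*,B^*$. Extending $P\mapsto P^*$ linearly to $W$, we get
\begin{equation}\label{det}
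PQ^*-QP^*=\det(P,Q)\,F\qquad(P,Q\in W),
\end{equation}
where the determinant is taken in the basis $A,B$.

For $r\in k^2$ define $e_r\colon W\to k^2$ by $e_r(P)=(P(r),P^*(r))$. This map has determinant $F(r)$. When $F(r)F(s)\ne0$ we put
$$g(r,s)=e_s^{-1}e_r\in GL(W),\qquad \det g(r,s)=F(r)/F(s).$$
A different choice of $A,B,A^*,B^*$ replaces $P^*$ by $cP^*+c'P$ with constants $c\ne0$ and $c'$, and leaves $g(r,s)$ unchanged. We may therefore compute $g(r,s)$ in any basis.

\begin{defn}
A form $P\in W$ is {\it regular} if it has no zero in common with $F$. The pencil $W$ is {\it general} if no non-zero member of $W\otimes\bar k$ divides $F$.
\end{defn}

If $W$ is general, then by \eqref{det} the forms $P$ and $P^*$ are linearly independent for every non-zero $P\in W\otimes\bar k$. In particular $P\mapsto P^*$ has no eigenvector, and so does not map $W$ into itself.

Let $P$ be regular. By \eqref{det}, $P$ and $P^*$ have no common zero, so $(P:P^*)$ is a map $\PP^1\to\PP^1$ of degree two. Let $\iota_P$ be the involution that exchanges the two points of each fibre. Explicitly,
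$$P(r)P^*(s)-P^*(r)P(s)=\det(r,s)\,b(r,s),$$
where $b$ is a bilinear form whose determinant is, up to sign, the resultant of $P$ and $P^*$, and $\iota_Pr$ is the point orthogonal to $r$ for $b$. Thus $\iota_P$ varies continuously with $P$ and $P^*$ over a local field, and is compatible with reduction modulo a prime at which the resultant is a unit.

Represent $\iota_P$ by a matrix $J$. Then $P\circ J=cP$ and $P^*\circ J=cP^*$ for a constant $c\ne0$. When $F(r)F(Jr)\ne0$ we call
$$g_r=c\,g(r,Jr)$$
the {\it loop} at $P$ with parameter $r$. It fixes $P$, it depends only on the line spanned by $P$ and on the point $r\in\PP^1(k)$, and
\begin{equation}\label{mult}
\det g_r=c^2F(r)/F(Jr).
\end{equation}
A commutator of two loops at $P$ fixes $P$ and has determinant $1$, so it is unipotent.

\begin{lemma}\label{loops}
Let $W$ be a general pencil and let $P\in W$ be regular.
\begin{enumerate}
\item Every set of more than $12$ points of $\PP^1(k)$ contains points $r_1,r_2$ for which the loops $g_{r_1},g_{r_2}$ at $P$ are defined and do not commute.
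\item Unless $P$ lies on one of at most $16$ lines of $W$, the involution $\iota_P$ sends no zero of $F$ to a zero of $F$.
\end{enumerate}
\end{lemma}

We call the lines in part 2 {\it exceptional}.

\begin{proof}
Over $\bar k$ choose coordinates in which $J(X,Y)=(-X,Y)$. Then $P$ and $P^*$ span the same space as $X^2$ and $Y^2$, and $c=1$. Let $Q\in W$ be independent of $P$, and let $\alpha,\beta$ be the coefficients of $XY$ in $Q,Q^*$. They are not both zero, since otherwise $*$ would map $W$ into itself. By \eqref{det}, $F-F\circ J$ is a non-zero multiple of the non-zero form $XY(\beta P-\alpha P^*)$.

The loop $g_r$ is undefined for at most $8$ points $r$, and by \eqref{mult} it has determinant $1$ for at most $4$ more. Choose $r_1$ outside these. Then $g_{r_1}$ has distinct eigenvalues, and we now take $Q$ to be its second eigenvector. If $g_r$ commutes with $g_{r_1}$, then $Q$ is an eigenvector of $g_r$, so $e_r(Q)$ and $e_{Jr}(Q)$ are proportional. This says that $r$ is a zero of
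$$Q\cdot(Q^*\circ J)-Q^*\cdot(Q\circ J)=2XY(\alpha Q^*-\beta Q).$$
As $W$ is general, this form is not zero. So at most $12$ points are excluded for $r_2$ as well.

For part 2, let $z$ be a zero of $F$. The map $e_z$ has rank one and its first coordinate is not identically zero, so there is a constant $c_z$ with $P^*(z)=c_zP(z)$ for all $P\in W$. For regular $P$, the zeros of $P^*-c_zP$ are $z$ and $\iota_Pz$. Since $P\mapsto P^*-c_zP$ is injective, the point $\iota_Pz$ determines $P$ up to a scalar. Each ordered pair of zeros of $F$ therefore excludes at most one line.
\end{proof}

The next lemma does not assume that the pencil is general. We use Weil's bound \cite[Theorem 5.41]{LN} in the following form: if $\chi$ is the Legendre symbol modulo $p$, and $f\in\F_p[x]$ has degree at most $4$ and is not a constant multiple of a square, then $|\sum_x\chi(f(x))|\le3\sqrt p$.

\begin{lemma}\label{finite}
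Let $k=\F_p$ with $p\ge29$, and suppose that $F$ has no zero in $\PP^1(\F_p)$. Let $A$ be a regular member of a pencil $W$. Then there are non-zero $r,s\in\F_p^2$ such that $g(r,s)A$ has two distinct zeros in $\PP^1(\F_p)$.
\end{lemma}

\begin{proof}
For $P\in W$ consider the binary quadratic form
$$D_P(\alpha,\beta)=\disc(\alpha P+\beta P^*).$$
If $P$ is regular, then $D_P$ has two distinct zeros, corresponding to the branch points of $(P:P^*)$.

The condition that $D_P$ be a multiple of $D_A$ is the vanishing of two quadratic forms in $P$. Suppose that both vanish identically. Then $D_P=d(P)D_A$ for a quadratic form $d$, so $D_P=0$ for some non-zero $P\in W\otimes\bar k$. Every combination of $P$ and $P^*$ is then a square, which forces both to be multiples of the square of one linear form. By \eqref{det} this square divides $F$, a contradiction. So $D_P$ is a multiple of $D_A$ on at most two lines of $W$.

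At most four lines of $W$ are not regular. On the other hand, each point of $\PP^1(\F_p)$ is a zero of exactly one line, and at most two of these points are double zeros. Hence at least $(p-1)/2>6$ lines have two distinct zeros in $\PP^1(\F_p)$. We may thus choose a regular $P$ with two such zeros, for which $D_P$ is not a multiple of $D_A$.

The character sum of a separable polynomial of degree one or two is at most $1$ in absolute value. With Weil's bound for the product $D_AD_P$, this gives
$$\sum_{x\in\F_p}\bigl(1+\chi(D_A(x,1))\bigr)\bigl(1+\chi(D_P(x,1))\bigr)\ge p-2-3\sqrt p>8.$$
The zeros of $D_AD_P$ contribute at most $8$. So for some $x$ the forms $xA+A^*$ and $xP+P^*$ have zeros $r$ and $s$ over $\F_p$. The non-zero vectors $e_r(A)$ and $e_s(P)$ are both orthogonal to $(x,1)$, and therefore $g(r,s)A$ is a multiple of $P$.
\end{proof}

\section{Construction of the prime $\ell$}

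Throughout this section $F\in\Z[X,Y]$ is a quartic form with non-zero discriminant and $F(1,0)F(0,1)\ne0$. The algebra $K$ and the element $\theta$ are as in the introduction, and we write $P(\theta)$ for $P(\theta,1)$.

Let $S$ be any finite set of places containing $\infty$, the primes less than $29$, and the primes dividing $F(1,0)\disc F$. The {\it size} $|\cdot|$ of a rational number, vector or form is the largest of the absolute values $|\cdot|_v$, $v\in S$, of its coordinates. Let $\eta>0$ be any number so small that $F(x,1)\ne0$ whenever $v\in S$, $x\in\Q_v$ and $|x|_v<\eta$. We shall determine the group
$$\Gamma=\Bigl\langle\,\Q^*,\ \frac{\theta-x}{\theta}\ :\ x\in\Q,\ |x|<\eta\,\Bigr\rangle\subset K^*.$$
Observe that $\Phi(\theta)\in\theta^2\Gamma$ for any rational quadratic form $\Phi$ such that $\Phi(x,1)$ has two rational roots, possibly equal, of size less than $\eta$.

Let $T$ be the set of primes $p\notin S$ for which $F$ has no zero in $\PP^1(\F_p)$. If $p\notin S\cup T$, then $F$ has a zero in $\PP^1(\Q_p)$ by Hensel's lemma, and there are infinitely many such primes. Let $R$ be the ring of rationals that are integral at every $p\in T$, and put
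$$H=\Q^*R[\theta]^*.$$
For coprime integers $x,y$ we have $F(x,y)\in R^*$ whenever $F(x,y)\neq0$. Hence $H$ contains every invertible $x-\theta y$ with $x,y\in\Q$, and $\Gamma\subset H$.

A vector over $R$ or $\Z_p$ is {\it primitive} if its coordinates generate the unit ideal. Let $T'\subset T$ be finite. As some prime lies outside $S\cup T$, the strong approximation theorem shows that $R$ is dense in $\prod_{v\in S}\Q_v\times\prod_{p\in T'}\Z_p$. The group $SL_2$ of this product is generated by elementary matrices, so $SL_2(R)$ is dense in it. Taking first columns, we obtain:
\begin{itemize}
\item[(SA)] Given vectors in $\Q_v^2$ for $v\in S$ and primitive vectors in $\Z_p^2$ for $p\in T'$, there is a primitive vector in $R^2$ as close as we wish to all of them.
\end{itemize}

We shall use pencils with a basis $A,B$ close to $X^2,Y^2$, and we write $A_t=A+tB$. If we require $A^*$ to have no term in $X^2$, then $A^*$ and $B^*$ are uniquely determined and depend continuously on $A$ and $B$.

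\begin{lemma}\label{move}
There is a $\delta>0$ with the following property. Suppose that
$$A-X^2,\quad B-Y^2,\quad r-(0,1),\quad s-(0,1),\quad t,\quad t'$$
are rational and of size at most $\delta$. Then $A,B$ span a pencil, $A_t$ and $A_{t'}$ are regular, and $F(r)F(s)\ne0$. If moreover $g(r,s)A_t$ is a multiple of $A_{t'}$, then $A_t(\theta)\in\Gamma A_{t'}(\theta)$.
\end{lemma}

\begin{proof}
The first assertions hold by continuity, since $F(0,1)\ne0$. As $\delta\to0$, the vector $e_r(A_t)$ tends to $(0,-F(0,1))$, so $c=A_t(r)/A_t^*(r)$ tends to $0$. The forms
$$\Phi=A_t-cA_t^*,\qquad \Phi'=A_{t'}-cA_{t'}^*$$
therefore tend to $X^2$. The first vanishes at $r$. The second vanishes at $s$, because $e_s(A_{t'})$ is proportional to $e_r(A_t)$. So both factor over $\Q$, and for small $\delta$ their roots have size less than $\eta$. Hence $\Phi(\theta),\Phi'(\theta)\in\theta^2\Gamma$. By \eqref{det}, $A_t\Phi'-A_{t'}\Phi$ is a multiple of $F$, which gives $A_t(\theta)\Phi'(\theta)=A_{t'}(\theta)\Phi(\theta)$.
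\end{proof}

Fix such a $\delta$. When $P=X^2$, the involution $\iota_P$ fixes $(0:1)$ and the loop with that parameter is the identity. By continuity we can therefore fix $\epsilon$ with $0<\epsilon<\delta/2$ so that the following holds. Suppose that $A-X^2$, $B-Y^2$ and $t_0$ are rational and of size at most $\epsilon$, and let $P=A_{t_0}$. Call a loop $g_r$ at $P$ {\it short} if $r\in\Q^2$ and $|r-(0,1)|\le\epsilon$. Then, with $GL(W)$ acting on $t$ through the lines spanned by the forms $A_t$:
\begin{itemize}
\item[(a)] for a short loop $g_r$, the point $\iota_Pr$ has a representative $s\in\Q^2$ with $|s-(0,1)|\le\delta$;
\item[(b)] short loops have positive determinant, and map the set $|t|_p\le\delta$ onto itself for each prime $p\in S$;
\item[(c)] any product of at most four short loops or their inverses maps the interval $|t|_\infty\le\delta/2$ into the interval $|t|_\infty\le\delta$.
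\end{itemize}

\begin{lemma}\label{unip}
Let $A,B,t_0$ and $P$ be as above. Assume that the pencil $W$ spanned by $A,B$ is general and that $P$ does not lie on an exceptional line. Let $n\in GL(W)$ be unipotent with $nP=P$, and suppose that each prime $p\in S\cup T$ satisfies one of the following conditions.
\begin{enumerate}
\item We have $n-1\in\Z_p(\kappa-1)$ for a commutator $\kappa$ of two short loops at $P$.
\item We have $p\in T$, the pencil $W$ has a $p$-integral basis that reduces to a basis of a general pencil over $\F_p$, and the matrix of $n$ in this basis is $p$-integral.
\end{enumerate}
Let $t,t'$ be rationals of size at most $\delta/2$ with $(t-t_0)(t'-t_0)>0$. If $nA_t$ is a multiple of $A_{t'}$, then $A_t(\theta)\in\Gamma A_{t'}(\theta)$.
\end{lemma}

\begin{proof}
We use the coordinate $u=1/(t-t_0)$, for which $A_t$ is a multiple of $B+uP$. An element $g\in GL(W)$ fixing $P$ acts by an affine map $u\mapsto(\det g)^{-1}u+b$, and is determined by this map. The unipotent elements are the translations. Let $G$ be the group generated by the short loops at $P$, and let $I\subset\Q$ be its group of translations. By Lemma \ref{loops}, $I$ contains a non-trivial commutator of two short loops, say the translation by $b_0$.

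We first show that $n\in G$. Let $n$ be the translation by $b$. It suffices to find, for each prime $p$, an element $b_p\in I$ with $b\in\Z_pb_p$, for then the ideal $\{j\in\Z: jb\in I\}$ lies in no $p\Z$. Under condition 1 this is our hypothesis.

Under condition 2 we work in the given basis. The resultant of the basis is a unit at $p$, so $*$ may be chosen $p$-integral, and it reduces to the corresponding map over $\F_p$. Scale $P$ to be primitive at $p$. Its reduction is regular: as $F$ has no zero in $\PP^1(\F_p)$, a common zero would force $P$ to divide $F$ modulo $p$. Thus the loops at $P$ are invertible over $\Z_p$ and reduce to the loops over $\F_p$. By Lemma \ref{loops} and weak approximation, there are two short loops whose reductions do not commute. For their commutator $\kappa$, the matrix $\kappa-1$ is $p$-integral and non-zero modulo $p$. Since $n-1$ is a $p$-integral multiple of it, condition 1 holds.

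Finally let $p\notin S\cup T$, and let $z$ be a zero of $F$ over $\Q_p$. As $P$ is not on an exceptional line, $F(Jz)\ne0$. By weak approximation and \eqref{mult}, there is a short loop $g_r$, with $r$ close to $z$ at $p$, such that $|\det g_r|_p<1$. Conjugation by $g_r$ multiplies $I$ by $(\det g_r)^{-1}$. So $I$ is $p$-adically unbounded, and $b_p$ exists. This proves that $n\in G$.

Let $E$ be the set of non-zero rationals $u$ for which the corresponding $t$ satisfies $|t|_p\le\delta$ for all primes $p\in S$. It is stable under $G$ by (b). For $u\in E$ with $|t|_\infty\le\delta$, let $h(u)$ be the class of $A_t(\theta)$ in $K^*/\Gamma$. The condition $|t|_\infty\le\delta/2$ defines two half-lines in $u$, one of each sign. By (a), (c) and Lemma \ref{move}, we have $h(gu)=h(u)$ whenever $u\in E$ lies on one of these half-lines and $g$ is a product of at most four short loops or their inverses. This has two consequences. First, $h(u\pm b_0)=h(u)$ for all such $u$. Second, each fixed element of $G$ preserves $h(u)$ for all $u\in E$ with $|u|_\infty$ sufficiently large.

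The coordinates $u$ and $u+b$ of the given $t$ and $t'$ lie on the same half-line. Choose the sign of $b_0$ to be that of $u$. Then for a large integer $j$,
$$h(u)=h(u+jb_0)=h(u+jb_0+b)=h(u+b),$$
as required.
\end{proof}

We can now show that a quadratic form which factors at the places of $S$ behaves as though it factored over $\Q$.

\begin{thm}\label{quad}
Let $A$ be a rational quadratic form with $|A-X^2|\le\epsilon$ and $A(\theta)\in H$. Suppose that for each $v\in S$ the polynomial $A(x,1)$ has two distinct roots in $\Q_v$, both of absolute value less than $\eta$. Then $A(\theta)\in\theta^2\Gamma$.
\end{thm}

\begin{proof}
Let $A'$ be a rational multiple of $A$ that is primitive over $R$. The ring $R[\theta]$ has the basis $1,\theta,\theta^2,\theta^3$, and its units are primitive vectors. Since $A'(\theta)$ is primitive and is a rational multiple of a unit, it is a unit. Thus $A'$ has no zero in common with $F$ modulo any $p\in T$. For $v\in S$ let $x_v\in\Q_v$ be a root of $A(x,1)$.

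\begin{claim}
There is a quadratic form $B$ over $R$ such that
\begin{enumerate}
\item[(i)] $|B-Y^2|\le\epsilon$, and $B(x_v,1)$ is a non-zero square in $\Q_v$ for each $v\in S$;
\item[(ii)] $A'$ and $B$ are linearly independent modulo every $p\in T$;
\item[(iii)] $A'$ and $B$ have no common zero modulo $p$ if $p\in T$ divides $\disc A'$;
\item[(iv)] $A$ and $B$ span a general pencil $W$.
\end{enumerate}
\end{claim}

As $R$ is a principal ideal domain, $A'$ belongs to a basis $A',C_1,C_2$ of the quadratic forms over $R$. Take $B=y_0A'+y_1C_1+y_2C_2$ with $y_0\in R$ and $(y_1,y_2)\in R^2$ primitive. Then (ii) holds. Condition (iii) concerns finitely many primes, and asks that $B$ should not vanish at the double zero of $A'$ modulo $p$. This is a soluble congruence condition on $(y_1,y_2)$. By (SA), the forms satisfying (ii) and (iii) are dense in the space of quadratic forms over $\prod_{v\in S}\Q_v$. Condition (i) holds near $Y^2$. Condition (iv) fails only if $B$ vanishes at a zero of $A$, or lies in the span of $A$ and one of the six quadratic divisors of $F$ over $\bar\Q$. These finitely many hyperplanes can be avoided, and the claim follows.

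\medskip

Let $\Lambda=RA'+RB$. From now on, determinants, integrality and the maximum norms $\|\cdot\|_p$ in $W$ refer to the basis $A',B$. Let $T_0$ be the set of $p\in T$ for which the reduction of $\Lambda$ is not a general pencil. It is finite by (iv). For a vector $z$ put
$$Q_z=B(z)A'-A'(z)B.$$
If $z\neq0$, this form spans the line of members of the pencil that vanish at $z$.

\begin{claim}
There is a primitive $P_1\in\Lambda$, as close to $A'$ as we wish at the places of $S$, with the following properties. We have $P_1(\theta)\in\Gamma A(\theta)$, and for each $v\in S\cup T_0$ there is a vector $z_v\in\Q_v^2$ with
$$Q_{z_v}=c_vP_1.$$
Here $c_v=1$ for $v\in S$, while for $p\in T_0$ the vector $z_p$ is primitive and $c_p\in\Z_p^*$.
\end{claim}

We take $P_1=g(r,s)A'$, where $r,s\in R^2$ are primitive vectors chosen by (SA). At the places of $S$ we take both very close to $(0,1)$. Then $P_1$ is close to $A'$, and $P_1(\theta)\in\Gamma A(\theta)$ by Lemma \ref{move}. For $v\in S$, the form $P_1$ has a zero $(x_v',1)$ with $x_v'\in\Q_v$ close to $x_v$, so $Q_{(x'_v,1)}=cP_1$ for some $c$. Comparing coefficients of $A'$ shows that $c$ is close to $B(x_v,1)$, and hence is a non-zero square. Rescaling $(x_v',1)$ gives $z_v$.

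If $p\in T$ and $A',B$ have no common zero modulo $p$, then $*$ may be chosen $p$-integral. Since $F(r)$ and $F(s)$ are units at $p$, we have $g(r,s)\in GL_2(\Z_p)$, and $P_1$ is primitive at $p$. If in addition $p\in T_0$, we prescribe $r$ and $s$ modulo $p$ by Lemma \ref{finite}. By Hensel's lemma $P_1$ then has a primitive zero $z_p\in\Z_p^2$. The form $Q_{z_p}$ is primitive, so $c_p$ is a unit.

There remain the primes $p\in T_0$ at which $A'$ and $B$ have a common zero. By (ii) this zero is unique, and so is defined over $\F_p$. By (iii), $A'$ has a second, simple, zero in $\PP^1(\F_p)$, at which $B$ does not vanish. We take $r$ and $s$ both so close to $(1,0)$ at $p$ that $P_1\equiv A'\pmod p$. The second zero lifts to a primitive zero $z_p$ of $P_1$, and again $Q_{z_p}$ is primitive. This proves the claim.

\medskip

Fix $P_1$ so close to $A'$ that it is a multiple of some $A_{t_1}$ with $|t_1|<\epsilon$, and that its roots in each $\Q_v$, $v\in S$, are distinct and of absolute value less than $\eta$. By (SA) there are primitive $z\in R^2$ as close as we wish to all the $z_v$. For such a $z$ put $P_2=Q_z$. Then $P_2$ is primitive in $\Lambda$, and is close to $c_vP_1$ for each $v\in S\cup T_0$. In particular it is a multiple of some $A_{t_2}$ with $|t_2|<\epsilon$. It has the rational zero $z$ and its roots have size less than $\eta$, so
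$$P_2(\theta)\in\theta^2\Gamma.$$
The theorem is therefore a consequence of the next claim.

\begin{claim}
If $z$ is close enough to the vectors $z_v$, then $P_1(\theta)\in\Gamma P_2(\theta)$.
\end{claim}

Let $\Sigma$ be the set of primes in $S\cup T_0$. We make two choices before choosing $z$.

First, let $L$ be the splitting field of $F$. It is unramified outside $S$. By the Kronecker--Weber theorem its largest abelian subfield lies in $\Q(\zeta_m)$, for some $m$ composed of primes of $S$.

Second, fix $C=A_\tau$, with $\tau$ rational, $|\tau|<\epsilon$ and $\tau\ne t_1$. By Lemma \ref{loops} there are two short loops at $C$ that do not commute. Keeping their parameters $r_1,r_2$ fixed, let $\kappa(P)$ denote the commutator of the loops at $P$ with these parameters. It depends continuously on the line of $P$ near that of $C$. Hence there are $\mu>0$ and $p$-adic neighbourhoods $V_p$ of the line of $C$ such that
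\begin{equation}\label{mu}
\|\kappa(P)-1\|_p\ge\mu\qquad\text{for $p\in\Sigma$ and $P$ on a line in $V_p$.}
\end{equation}
For $p\in S$ we take $V_p$ inside the set $|t|_p\le\epsilon$.

Now write $P_2=xP_1+yC$. As $z$ approaches the vectors $z_v$, we have $x\to c_p$ and $y\to0$ at each $p\in\Sigma$. If $y=0$ there is nothing to prove, so assume $y\ne0$ and put $\Delta=\det(P_1,P_2)\ne0$. For a non-zero rational $\ell$ define
\begin{equation}\label{n}
P_0=\ell P_1-P_2,\qquad n(P)=P+\frac{\det(P_0,P)}{\ell\Delta}\,P_0 .
\end{equation}
Then $n$ is unipotent, $nP_0=P_0$ and $nP_2=\ell P_1$. For $\ell=x$ we have
$$P_0=-yC,\qquad nC=C,\qquad nP_1=P_1-(y/x)C.$$
We may therefore fix $z$ so that $x$ is a unit at the primes of $\Sigma$, $x\equiv1\pmod m$, and $\|n-1\|_p<\mu$ for $\ell=x$ and all $p\in\Sigma$. We impose two kinds of conditions on $\ell$.
\begin{enumerate}
\item[(A)] For $p\in\Sigma$, the number $\ell$ is so close to $x$ at $p$ that the line of $P_0$ lies in $V_p$ and $\|n-1\|_p<\mu$. We also ask that $\ell\equiv1\pmod m$.
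\item[(B)] For $p\in T\setminus T_0$ with $p^e\,\|\,\Delta$ and $e\ge1$, we have $\ell P_1\equiv P_2\pmod{p^e}$.
\end{enumerate}
As $P_1$ and $P_2$ are primitive, (B) prescribes a unit modulo $p^e$. So all these conditions hold on a reduced residue class modulo some multiple $m'$ of $m$, and this class is $1$ modulo $m$. Since $L\cap\Q(\zeta_{m'})\subset\Q(\zeta_m)$, the Chebotarev density theorem \cite[Chapter VII, \S13]{N} gives infinitely many primes $\ell$ in the class that split completely in $L$. Such a prime does not belong to $T$.

Write $P_i=\alpha_iA_{t_i}$ for $i=0,1,2$. As $\ell$ tends to infinity through these primes, the numbers $t_0$ are distinct and tend to $t_1$ in $\mathbb{R}$. We fix $\ell$ so large that $|t_0|_\infty\le\epsilon$ and $P_0$ does not lie on an exceptional line. With (A) this gives $|t_0|\le\epsilon$. The numbers $\alpha_1$ and $\alpha_2$ have the same sign, because $P_2$ is close to $P_1$ at the real place. Also
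$$\ell\alpha_1(t_1-t_0)=\alpha_2(t_2-t_0)\ne0,$$
so $(t_1-t_0)(t_2-t_0)>0$.

We apply Lemma \ref{unip} at $A_{t_0}$. For $p\in\Sigma$, the maps $n-1$ and $\kappa(P_0)-1$ are proportional, so (A) and \eqref{mu} give condition 1. For $p\in T\setminus T_0$, the prime $\ell$ is a unit and $P_0/\Delta$ is integral at $p$ by (B). Hence $n$ is $p$-integral by \eqref{n}, which is condition 2. Since $nP_2=\ell P_1$, the lemma gives the claim.
\end{proof}

Put $K_S=\prod_{v\in S}K\otimes\Q_v$.

\begin{cor}\label{open}
The group $\Gamma$ has the following properties.
\begin{enumerate}
\item It contains every element of $H$ that is sufficiently close to $1$ in $K_S$.
\item There is a positive integer $M$, composed of primes of $S$, such that $\Gamma$ contains every $\gamma\in R[\theta]^*$ that is positive at all real embeddings of $K$ and is congruent to $1$ modulo $M$ at the primes dividing $M$.
\end{enumerate}
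\end{cor}

\begin{proof}
Fix $C=(X-a_1Y)(X-a_2Y)$, where $a_1,a_2$ are distinct non-zero rationals of size less than $\eta$, so small that $|C-X^2|<\epsilon$. Then $C(\theta)\in\theta^2\Gamma$. Let $\phi\colon K\to\Q$ be the coefficient of $\theta^3$ in the basis $1,\theta,\theta^2,\theta^3$. For $\gamma$ near $1$ put
$$x=\frac{\phi(\gamma C(\theta))}{\phi(\gamma C(\theta)/\theta)}.$$
At $\gamma=1$ the numerator is $0$ and the denominator is $-a_1a_2F(1,0)/F(0,1)\ne0$. By the choice of $x$,
$$\gamma\,C(\theta)\,\frac{\theta-x}{\theta}=A(\theta)$$
for a rational quadratic form $A$. As $\gamma\to1$ in $K_S$ we have $x\to0$ and $A\to C$. So if $\gamma\in H$ is close enough to $1$, then $|x|<\eta$ and Theorem \ref{quad} applies to $A$. It follows that $\gamma\in\Gamma$.

Let $\bar\Gamma$ be the closure of $\Gamma$ in $K_S^*$. Part 1 and the inclusion $\Gamma\subset H$ show that $\Gamma=\bar\Gamma\cap H$. By weak approximation, $\bar\Gamma$ contains all elements
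$$c\,\theta^{-3}(\theta-x_1)(\theta-x_2)(\theta-x_3)$$
where, at each $v\in S$, we have $c\in\Q_v^*$ and $x_1,x_2,x_3$ are distinct elements of $\Q_v$ of absolute value less than $\eta$. These elements form a non-empty open set. Thus $\bar\Gamma$ is an open subgroup. It therefore contains the identity component of $(K\otimes\mathbb{R})^*$ and a neighbourhood of $1$ at the primes of $S$, and part 2 follows.
\end{proof}

\section{Sign changes for $\lambda(F(x,y))$}

We now deduce the three theorems of the introduction. We use the fact that $\Z_p[\theta]$ is the maximal order of $K\otimes\Q_p$ for $p\notin S$. Thus $\gamma\in K^*$ lies in $R[\theta]^*$ exactly when it is a unit at all primes above $T$.

\begin{proof}[Proof of Theorem \ref{main}]
It is enough to prove the density statement. If it fails, then $\lambda(F(x,y))$ is constant on the rational points of a non-empty open set $U\subset\prod_{v\in S}\PP^1(\Q_v)$, which we may take to contain no rational zero of $F$.

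Let $F_1$ be the product of the irreducible factors of $F$ that occur to an odd power. It has degree $2$ or $4$, and $\lambda(F_1(x,y))$ is also constant on the rational points of $U$. Replace $F$ by $F_1$ if the degree is $4$, and by the product of $F_1$ and two suitable linear forms otherwise. We may thus assume that $F$ has non-zero discriminant and is divisible by $F_1$. After a linear substitution with integer coefficients and non-zero determinant, we may also assume that $(0:1)\in U$ and $F(1,0)F(0,1)\ne0$. Enlarge $S$ as in Section 3, and take $\eta$ so small that $(x:1)\in U$ whenever $|x|<\eta$.

Let $K'=\Q[x]/(F_1(x,1))$, a direct factor of $K$. For $\gamma\in K^*$ with image $\gamma'$ in $K'$, put $\psi(\gamma)=\lambda(N_{K'/\Q}\gamma')$. The character $\psi$ is trivial on $\Q^*$, because $K'$ has even degree. Also
$$\psi\Bigl(\frac{\theta-x}{\theta}\Bigr)=\lambda\Bigl(\frac{F_1(x,1)}{F_1(0,1)}\Bigr)=1\qquad(|x|<\eta).$$
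Hence $\psi$ is trivial on $\Gamma$.

Let $K_1$ be a field factor of $K'$ and let $M$ be as in Corollary \ref{open}. Choose a prime $q\notin S$ that splits completely in the narrow ray class field of $K_1$ modulo $M$. A prime ideal of $K_1$ above $q$ then has norm $q$, and has a totally positive generator $\pi\equiv1\pmod M$ (see \cite[Chapter VI, \S7]{N}). The form $F$ has a zero modulo $q$, so $q\notin T$. Let $\gamma\in K^*$ have component $\pi$ in $K_1$ and $1$ in the other factors. By Corollary \ref{open} we have $\gamma\in\Gamma$. But $\psi(\gamma)=\lambda(q)=-1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hasse}]
The local conditions are clearly necessary. For the converse, we may translate $\theta$ by an integer so that $F(0,1)\ne0$, and we choose any $S$ and $\eta$ as in Section 3. Let $\Gamma_0$ be the global group in the statement. It contains $\Q^*$, and so all invertible $x-\theta y$ with $x,y\in\Q$. Thus $\Gamma\subset\Gamma_0\subset H$.

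Let $\gamma$ satisfy the local conditions. For $p\in T$, every non-zero $x-\theta y$ with $x,y\in\Q_p$ lies in $\Q_p^*\Z_p[\theta]^*$, and hence so does $\gamma$. As $\gamma$ is a unit at all but finitely many primes, we get $\gamma\in H$. By weak approximation, an element of $K_S^*$ that equals $x-\theta y$ at one place and $1$ at the others is a limit of elements of $\Gamma_0$. The conditions at the places of $S$ therefore give $\gamma_0\in\Gamma_0$ with $\gamma/\gamma_0$ as close to $1$ as we wish. By Corollary \ref{open} we have $\gamma/\gamma_0\in\Gamma$, and so $\gamma\in\Gamma_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{values}]
Let $V\subset V'$ be the two groups in the statement, and choose $S$ and $\eta$ as in Section 3. The group $V$ contains the fourth powers and the numbers $|N_{K/\Q}\gamma|$ with $\gamma\in\Gamma$. As $V'/V$ is killed by $4$, it suffices to show that it is finitely generated.

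Let $V''$ be generated by the primes $q\notin S\cup T$. Then $V'$ is generated by $V''$, the fourth powers and some of the primes of $S$. For each $q\notin S\cup T$ choose a prime ideal of $K$ of norm $q$. This defines a homomorphism from $V''$ to the narrow ray class group of $K$ modulo $M$, whose kernel has finite index. Every element of the kernel is the norm of a totally positive $\gamma\in R[\theta]^*$ congruent to $1$ modulo $M$. By Corollary \ref{open} the kernel lies in $V$, and the theorem follows.
\end{proof}

\end{document}
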